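# Quantum K-invariants and the $p$-adic Gamma conjectures for Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bai, Pomerleano and Seidel conjectured that the quantum connection carries an overconvergent Frobenius structure whose constant term is the $p$-adic Gamma class, and that its slopes are given by the Betti numbers. We prove both conjectures for every smooth complex Fano variety and every prime. The radius of convergence we obtain is optimal. We also show that the regularized quantum period of every Fano manifold has integer coefficients satisfying the Gauss and Lucas congruences. The proofs use no mirror. They treat quantum K-invariants as $p$-adic analytic functions of the loop parameter $q$.

## 1. Introduction

Porta and Yu [PY] construct quantum K-invariants as a tool for the non-archimedean approach to mirror symmetry. Unlike Gromov–Witten invariants, these invariants are integers. We use this integrality to prove a prediction of mirror symmetry. We need only the algebraic invariants of [Lee], which the construction of [PY] also yields. Non-archimedean geometry enters through the parameter $q$.

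Mirror symmetry predicts that the quantum connection of a Fano manifold is the Gauss–Manin connection of a Landau–Ginzburg potential. It should then carry, for each prime $p$, the Frobenius structure that computes the exponential sums of that potential. Bai, Pomerleano and Seidel [BPS] made this into two precise conjectures.

### Statements

Let $X$ be a connected smooth complex Fano variety of dimension $n\ge 1$. Put $H=H^{\rm even}(X,\mathbb Q)$, and let $\mu$ be the operator acting on $H^{2k}$ by $k$. The letter $\beta$ denotes an effective class in $H_2(X,\mathbb Z)/\text{torsion}$, and $|\beta|=c_1(X)\cdot\beta$. For a series $A(Q)=\sum A_\beta Q^\beta$ and a scalar $c$, we write
$$A(cQ^m)=\sum_\beta A_\beta\,c^{|\beta|}Q^{m\beta}.$$

The fundamental solution of small quantum cohomology is $S(Q)=\sum S_\beta Q^\beta$, where $S_0=1$ and
$$S_\beta(a)=\sum_{k\ge0}{\rm ev}_{1*}\big(\psi_1^k\,{\rm ev}_2^*a\cap[\overline M_{0,2}(X,\beta)]^{\rm vir}\big).$$
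For $D\in H^2$, put $\theta_DQ^\beta=(D\cdot\beta)Q^\beta$. Then $\theta_DS+DS=S\circ(D*_Q)$.

Fix a prime $p$. Normalize the valuation on $\mathbb C_p$ by $v(p)=1$, and choose $\pi$ with $\pi^{p-1}=-p$. Let $\Gamma_p(X)=\prod\Gamma_p(x_i)$, where the $x_i$ are the Chern roots of $T_X$ and $\Gamma_p$ is the Taylor series at $0$ of Morita's Gamma function. Define
$$\Phi(t)=S(\pi t)^{-1}\,\Gamma_p(X)\,p^{-\mu}\,S(\pi t^p).\tag{1.1}$$
It satisfies
$$\theta_D\Phi+(D*_{\pi t})\,\Phi=p\,\Phi\,(D*_{\pi t^p}).\tag{1.2}$$
Thus $\Phi$ is a formal Frobenius structure with constant term $\Gamma_p(X)p^{-\mu}$. Its one-variable specialization $t^\beta\mapsto t^{|\beta|}$ is the series studied in [BPS].

**Theorem A (overconvergence).** *For every $\varepsilon>0$ there is a constant $C$ such that*
$$v\big((\Phi^{\pm1})_\beta\big)\ \ge\ \Big(\frac{p-1}{p^2}-\varepsilon\Big)|\beta|-C\qquad\text{for all }\beta.$$
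*In particular, the one-variable specializations of $\Phi^{\pm1}$ converge for $|t|<p^{(p-1)/p^2}$. For the blow-up of $\mathbb P^2$ at a point, this is the exact radius of convergence of $\Phi$.*

So $\Phi$ can be evaluated at Teichmüller points.

**Theorem B (slopes).** *Let $f\ge1$, and let $\chi$ be a character of $H_2(X,\mathbb Z)/\text{torsion}$ with values in the $(p^f-1)$-st roots of unity in $\mathbb C_p$. For every $k$, the operator*
$$\Phi(\chi)\,\Phi(\chi^p)\cdots\Phi(\chi^{p^{f-1}})$$
*has exactly $b_{2k}(X)$ eigenvalues of valuation $-kf$, counted with multiplicity. Each of them has the form $p^{-kf}(1+\eta)$ with $v(\eta)>0$.*

Theorem A proves Conjecture 1.2 of [BPS] for Fano varieties. Theorem B, with $f=1$ and $\chi(\beta)=\vartheta^{|\beta|}$ for $\vartheta^{p-1}=1$, proves Conjecture 1.5 of [BPS] for Fano varieties. The conjectures are stated there for odd $p$ and for all monotone symplectic manifolds. We allow $p=2$ and all Novikov variables, but we do not treat non-algebraic symplectic manifolds.

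The regularized quantum period [CCGGK] has coefficients $c_0=1$, $c_1=0$ and
$$c_d=d!\sum_{|\beta|=d}\langle {\rm pt}\,\psi^{d-2}\rangle_{0,1,\beta}\qquad(d\ge2).$$

**Theorem C (periods).** *The $c_d$ are integers. They satisfy*
$$\sum_{m\mid d}\operatorname{M\ddot ob}(m)\,c_{d/m}\equiv0\pmod d,\qquad c_{ap+r}\equiv c_a\,c_r\pmod p\quad(0\le r<p).$$

### Previous results

Overconvergent Frobenius structures were constructed for $\mathbb P^1$ by Dwork [Dw] and for $\mathbb P^n$ by Sperber [Sp1]. Sperber computed the slopes for $p\ge n+3$ [Sp2].

Bai, Pomerleano and Seidel proved their Conjecture 1.2 for toric Fano varieties and Grassmannians, and Conjecture 1.5 for ${\rm Gr}(k,N)$ when $p\ge N+2$. As they explain, [XZ] and [LT] give an overconvergent Frobenius structure for minuscule flag varieties, without identifying its constant term. All these results rely on an explicit mirror or an explicit differential equation.

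For general Fano manifolds, the known results concern the reduction of the connection modulo $p$; see [PS]. An analogue for Calabi–Yau threefolds is proved in [BLP]. Theorem C is elementary when $X$ has an integral Laurent polynomial mirror. Under hypotheses on an anticanonical divisor, the $c_d$ are interpreted as curve counts in [Ma].

### Method

Quantum K-theory gives a $q$-deformation $\widetilde T(q,Q)$ of $S(Q)$. Its coefficients are rational functions with integral numerators and cyclotomic denominators. We deform (1.1) to a function $F(q,Q)$ on a $p$-adic disc containing the $p$-th roots of unity. We choose the deformation so that, by a theorem of Givental and Tonita, its poles at these roots cancel. Integrality bounds $F$ on the boundary of the disc, and the maximum principle then bounds $F(1,Q)$. The class $\Gamma_p(X)$ arises by continuing the Givental–Tonita operator analytically from a primitive $p$-th root of unity to $q=1$.

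Several ingredients have precedents. Cancellation of poles at roots of unity, and its relation to Frobenius structures, was studied for quiver varieties by Smirnov and by Koroteev–Smirnov [Sm, KS]. Proposition 3.1 is an operator version of the confluence theorem of Milanov–Roquefeuil [MR]. The function in Section 4 is a relative of Koblitz's $q$-Gamma function [Ko]. The iteration in Section 7 follows the construction of slope filtrations by Dwork and Katz [Ka].

## 2. The input from quantum K-theory

Identify $K^0_{\rm top}(X)\otimes\mathbb Q$ with $H$ by the Chern character. Let $\Lambda\subset H$ be the image of $K^0_{\rm top}(X)$. The Adams operation $\Psi^m$ becomes $m^\mu$. Define $T(q,Q)=\sum T_\beta(q)Q^\beta$ by $T_0=1$ and
$$T_\beta(q)\,a={\rm ev}_{1*}\Big(\frac{\mathcal O^{\rm vir}\otimes{\rm ev}_2^*a}{1-qL_1}\Big),$$
using the K-theoretic push-forward from $\overline M_{0,2}(X,\beta)$. The following facts are standard ([Lee], [IMT, §2]).

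**(K)** For $\beta\ne0$, $T_\beta$ is a rational function of $q$. It has poles only at roots of unity and vanishes at $\infty$. Its Taylor coefficients at $q=0$ preserve $\Lambda$. By the string equation, $T_\beta(q)1=O(q^{-2})$ at $\infty$.

Near a root of unity $\zeta$ we always write $q=\zeta e^{-z}$. A $Q$-series is *regular at $\zeta$* if none of its coefficients has a pole at $z=0$. Put $[m]_Y=1+Y+\dots+Y^{m-1}$.

We also use the fundamental solution of big quantum cohomology,
$$S(\tau,Q,z)a=a+\sum_{(\beta,k)\ne(0,0)}\frac{Q^\beta}{k!}\,{\rm ev}_{1*}\Big(\frac{{\rm ev}_2^*a\,\prod_{i=3}^{k+2}{\rm ev}_i^*\tau}{z-\psi_1}\cap[\overline M_{0,k+2}(X,\beta)]^{\rm vir}\Big).$$
It satisfies $z\partial_aS=S\circ(a*_\tau)$, and $S(0,Q,1)=S(Q)$.

### Two characteristic classes

Let $\Delta_1$ be the Euler–Maclaurin expansion of $\prod_i\prod_{r\ge1}{\rm td}(x_i+rz)$, as in [GT, §5]. We need only its shape:
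$$\log\Delta_1=\sum_{k\ge-1,\ l+k\ge1}a_{l,k}\,{\rm ch}_l(T_X)\,z^k,\qquad a_{l,k}\in\mathbb Q.\tag{2.1}$$

Now let $\zeta$ be a primitive $m$-th root of unity with $m\ge2$, and put $y=e^{-x}$. Let $\delta_\zeta(x,z)$ be the Euler–Maclaurin expansion of $\prod_{r\ge1}(1-y^mq^{m^2r})/(1-yq^r)$, normalized to equal $1$ at $x=0$. Precisely, it is the unique element of $1+x\,\mathbb Q(\zeta)[[x,z]]$ with
$$\frac{\delta_\zeta(x+mz,z)}{\delta_\zeta(x,z)}=\frac{\prod_{r=1}^{m-1}(1-yq^r)}{[m]_{yq^m}}.\tag{2.2}$$
It exists and is unique for two reasons. The right side equals $1$ at $z=0$. Also, over any field $k$ of characteristic zero, the map $g\mapsto(g(x+mz,z)-g(x,z))/z$ is a bijection $x\,k[[x,z]]\to k[[x,z]]$.

Put
$$\Delta_\zeta=\prod_i\delta_\zeta(x_i,z),\qquad T^{(m)}(q,Q)=m^{\mu}\,T(q^{m^2},Q^m)\,m^{-\mu}.$$

The following theorem is the only deep result that we quote.

**Theorem 2.1** (Givental–Tonita, building on Coates–Givental; [GT, §§5–6], [To, Theorem 2.1], [Gi, Theorem 1]).

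1. *At $q=1$ we have $T=\Delta_1\,S(\tau,Q,z)\,R_1$ for some $\tau\in H[[Q]]$, with $R_1^{\pm1}$ regular.*
2. *At a primitive $m$-th root of unity $\zeta\ne1$ we have $T=\Xi_m\Delta_\zeta\,T^{(m)}R_\zeta$, with $R_\zeta^{\pm1}$ regular. Here $\Xi_m\in1+H^{>0}$ is a normalizing class, independent of $q$, $Q$ and $\zeta$.*

*Comparison with the sources.* They state the theorem for the big $J$-function $\mathcal J(\mathbf t)$. Its expansion at $q=1$ lies on the "fake" cone, which is $\Delta_1$ times the cohomological cone. Its expansion at $\zeta$ lies in a fixed linear space. That space is obtained from the tangent space to the fake cone at $\mathcal J(0)$ by applying $\Psi^m$ and multiplying by $\Xi_m\Delta_\zeta$. Their local coordinate at $\zeta$ is our $q^m$, which accounts for $q^{m^2}$.

The columns of $T$ are the derivatives of $\mathcal J$ at $0$, and the tangent spaces to the cohomological cone are the column spans of the operators $S(\tau,Q,z)$. This gives the two factorizations. The regular factors are invertible because they are invertible modulo $Q$.

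The closed formula printed in [To, Gi] corresponds to starting the product for $\delta_\zeta$ at $r=0$, that is, to $\Xi_m=\prod_i([m]_{e^{-x_i}}/m)$. A test on $\mathbb P^1$ selects $r\ge1$, that is, $\Xi_m=1$, in our conventions. We carry an arbitrary $\Xi_m$, so nothing depends on this normalization.

Statement (2) concerns series over $\mathbb Q(\zeta)$, so we may read it in $\mathbb C_p$.

**Lemma 2.2.** *Let $\kappa\in1+w\,\mathbb C_p[[w]]$. Then $T(e^{-w},Q)^{-1}\,\kappa^{c_1(X)/w}\,T(e^{-w},\kappa Q)$ is regular at $w=0$.*

*Proof.* Let $\mathcal L$ be the module of vector-valued series $g$ for which $T^{-1}g$ is regular. By Theorem 2.1(1), it is spanned by the columns of $\Delta_1S(\tau(Q),Q,w)$.

The divisor equation, the equation $w\partial_aS=S\circ(a*_\tau)$ and the chain rule show that $\mathcal D=c_1(X)+w\theta_{c_1(X)}$ preserves $\mathcal L$. The series $\exp(w^{-1}\log\kappa\cdot\mathcal D)$ converges $w$-adically on each coefficient of $Q$, so it also preserves $\mathcal L$. It sends $g(Q)$ to $\kappa^{c_1(X)/w}g(\kappa Q)$. ∎

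## 3. The limit $q\to1$, and denominators

For $A\in{\rm End}(H)$, let $A^{[j]}$ be the component that maps each $H^{2k}$ to $H^{2k+2j}$. Define
$$\widetilde T(q,Q)=(1-q)^\mu\,T\big(q,(1-q)Q\big)\,(1-q)^{-\mu}=\sum_{\beta,j}(1-q)^{|\beta|+j}\,T_\beta^{[j]}(q)\,Q^\beta .$$

**Proposition 3.1.** *The series $\widetilde T$ is regular at $q=1$, and $\widetilde T(1,Q)=S(Q)$. Moreover, $T_\beta^{[j]}=0$ if $\beta\ne0$ and $|\beta|+j\le0$.*

*Proof.* Give a term $A^{[j]}z^kQ^\beta$ the *level* $|\beta|+j$ and the *weight* $|\beta|+j+k$. Both are additive under multiplication. By the dimension axiom, $S(0,Q,z)$ has weight $0$, and $S(0,Q,z)-1$ has positive level. We must prove:

- (a) at $q=1$, $T=S(0,Q,z)+(\text{positive weight})$;
- (b) $T-1$ has positive level.

*Step 1.* Let $\tau_0=\tau|_{Q=0}$. By Theorem 2.1(1), the class $\Delta_1e^{\tau_0/z}$ and its inverse are regular. So $\tau_0\in H^{\ge4}$ by (2.1), and $\Delta_1e^{\tau_0/z}=1+(\text{positive weight})$. Put
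$$W=\Delta_1S(\tau,Q,z)\,(\Delta_1e^{\tau_0/z})^{-1}.$$
Then $T=WR$ with $R$ regular and $W_0=R_0=1$.

By the dimension axiom, inserting a term $aQ^\beta$ of $\tau$ with $a\in H^{2i}$ adds $|\beta|+i-1$ to the weight. This number is positive, except when $i=0$ and $|\beta|=1$, in which case it is zero. Let $\tau'=\sum_{|\beta|=1}\tau'_\beta Q^\beta$ be the sum of these exceptional scalar terms. The string equation gives
$$W=e^{\tau'/z}S(0,Q,z)+(\text{positive weight}).$$

Suppose $|\beta|=1$. By Theorem 2.1(2), $T_\beta$ has no pole other than $q=1$. The $H^0\to H^0$ entry of $S_\beta$ is $\langle{\rm pt},1\rangle_{0,2,\beta}=0$. So the same entry of $T_\beta$ equals $\tau'_\beta/(1-q)$. By (K), this entry is $O(q^{-2})$ at $\infty$. Hence $\tau'=0$.

*Step 2.* We use induction on $d=|\beta|\ge1$. Assume (a) and (b) in degrees less than $d$.

In those degrees, $R=W^{-1}T$ equals $1$ plus terms of positive weight. Therefore
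$$T_\beta-R_\beta=\sum_{\beta'\ne0}W_{\beta'}R_{\beta-\beta'}$$
agrees with the $Q^\beta$-term of $S(0,Q,z)$ up to terms of positive weight. Since $R_\beta$ is regular, this proves (a) for $T_\beta^{[j]}$ when $d+j>0$. It also shows that $T_\beta^{[j]}$ has no pole at $q=1$ when $d+j\le0$.

Now take $\zeta\ne1$, of order $m$. By induction, $T^{(m)}-1$ has positive level in degrees at most $d$. Also $R_\zeta=(\Xi_m\Delta_\zeta T^{(m)})^{-1}T$ has nonnegative level in degrees less than $d$. The principal part of $T_\beta$ at $\zeta$ is that of
$$\Xi_m\Delta_\zeta\sum_{\beta'\ne0}T^{(m)}_{\beta'}R_{\zeta,\beta-\beta'},$$
which has positive level.

So when $d+j\le0$, the rational function $T_\beta^{[j]}$ has no poles. It vanishes at $\infty$, hence is zero. This proves (b) and the rest of (a). ∎

Let $\varphi_m$ be the $m$-th cyclotomic polynomial, and put
$$[d]_q!=\prod_{m=2}^d\varphi_m(q)^{\lfloor d/m\rfloor},\qquad \Pi_d(q)=\prod_{m=2}^d\varphi_m(q)^{\lfloor d/m\rfloor+n}.$$

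**Corollary 3.2.** *There is an integer $N_0\ge1$ such that $N_0\,\Pi_{|\beta|}(q)\,(\widetilde T^{\pm1})_\beta\in{\rm End}(\Lambda)[q]$ for all $\beta$.*

*Proof.* By Proposition 3.1, both $\widetilde T^{\pm1}$ are regular at $1$. So $(T^{\pm1})_\beta$ has a pole of order at most $|\beta|+n$ at $1$.

By Theorem 2.1(2), its pole at a primitive $m$-th root of unity then has order at most $\lfloor|\beta|/m\rfloor+n$. There is no pole there if $m>|\beta|$. Thus $\Pi_{|\beta|}(\widetilde T^{\pm1})_\beta$ is a polynomial.

Choose $N_0$ so that $N_0A^{[j]}\in{\rm End}(\Lambda)$ for all $A\in{\rm End}(\Lambda)$ and all $j$. Expanding at $q=0$ and using (K) gives the claim. ∎

## 4. Continuing $\Delta_\zeta$ to the $p$-adic Gamma class

Fix a rational number $b$ with $1/p<b<1$. Let $\mathcal A$ be the Tate algebra over $\mathbb C_p$ of the closed disc
$$\mathbb D=\{q:\ v(q-1)\ge b/(p-1)\}.$$
The roots of unity in $\mathbb D$ are exactly the $p$-th roots of unity. Let $v_b$ be the Gauss valuation on $\mathcal A$, extended to its fraction field. The maximum principle says that $v(g(1))\ge v_b(g)$ for $g\in\mathcal A$.

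For analytic functions on a closed polydisc, write $g\equiv g'$ if $g-g'$ has positive Gauss valuation. From $[p]_Y=\sum_{i=1}^p\binom pi(Y-1)^{i-1}$ we get
$$v_b([p]_q)=b,\qquad v_b(1-q^p)=\frac{pb}{p-1}>\frac1{p-1},\tag{4.1}$$
$$[p]_Y/p\equiv1\quad\text{whenever $Y-1$ has Gauss valuation}>\tfrac1{p-1}.\tag{4.2}$$

Define
$$u=\frac{[p]_q-(1-q)^{p-1}}p\in\mathbb Z[q],\qquad \kappa=\frac{-pu}{(1-q)^{p-1}}=1-\frac{[p]_q}{(1-q)^{p-1}}.$$
Then $u(1)=1$, so $u\equiv1$. Also $\kappa(\zeta)=1$ for every primitive $p$-th root of unity $\zeta$.

**Lemma 4.1.** *There is a series $\ell(\xi,q)\in\xi\,\mathcal A[[\xi]]$ with the following properties.*

1. *$\exp\ell(\xi,1)=\Gamma_p(\xi)$.*
2. *For each primitive $p$-th root of unity $\zeta$, with $q=\zeta e^{-z}$,*
$$\exp\ell\Big(\frac{x}{1-q},q\Big)=\delta_\zeta(x,z)\,\kappa^{x/(pz)}\quad\text{in }\mathbb C_p[[x,z]].$$

*Proof.* Since $b>1/p$, we can choose a rational $\gamma$ with $(1-b)/(p-1)<\gamma<b$. Work on $\mathbb D\times\{v(\xi)\ge\gamma\}$.

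On this polydisc, $x=(1-q)\xi$ has Gauss valuation greater than $1/(p-1)$. So $y=e^{-x}$ is analytic, and $(1-y)/x\equiv1$. Hence
$$\frac{1-yq^r}{1-q}=[r]_q+q^r\xi\,\frac{1-y}{x}\equiv r.$$
Define
$$\rho(\xi,q)=\kappa\,\frac{\prod_{r=1}^{p-1}(1-yq^r)}{[p]_{yq^p}}=-u\cdot\frac p{[p]_{yq^p}}\cdot\prod_{r=1}^{p-1}\frac{1-yq^r}{1-q}.$$
By (4.1), (4.2) and Wilson's theorem, $\rho$ is analytic and $\rho\equiv-(p-1)!\equiv1$. Therefore
$$\log\rho=\sum_{k\ge0}h_k(q)\,\xi^k,\qquad h_k\in\mathcal A,\qquad v_b(h_k)+k\gamma\to\infty .$$

Put $\sigma=-\log(q^p)/(1-q)$. This is $[p]_q$ times a unit of $\mathcal A$ that is $\equiv1$. In particular $v_b(\sigma)=b$. Also $\sigma(1)=p$. Since $\rho(\xi,\zeta)=1$ for each primitive $p$-th root of unity $\zeta$, we have $h_k/\sigma\in\mathcal A$.

Using the Bernoulli polynomials $B_k$, set
$$\ell(\xi,q)=\sum_{k\ge0}\frac{h_k}{\sigma}\cdot\sigma^{k+1}\,\frac{B_{k+1}(\xi/\sigma)-B_{k+1}(0)}{k+1}.$$
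Each term lies in $\xi\mathcal A[\xi]$. Bernoulli numbers have valuation at least $-1$. So on $\mathbb D\times\{v(\xi)\ge b\}$, the $k$-th term has valuation at least
$$v_b(h_k)+kb-1-v(k+1).$$
This tends to infinity because $b>\gamma$. Thus $\ell$ is analytic on that polydisc, which is stable under $\xi\mapsto\xi+\sigma$. It satisfies
$$\ell(\xi+\sigma,q)-\ell(\xi,q)=\log\rho(\xi,q).\tag{4.3}$$

At $q=1$ we have $\rho=-\prod_{r=1}^{p-1}(\xi+r)$. For $\xi\in p\mathbb Z_p$, this equals $\pm\Gamma_p(\xi+p)/\Gamma_p(\xi)$. Since $\log(-1)=0$, equation (4.3) gives $\ell(\xi,1)=\log\Gamma_p(\xi)$ on $p\mathbb N$. By continuity the same holds on $p\mathbb Z_p$. This proves (1).

Near $\zeta$, the shift $\xi\mapsto\xi+\sigma$ is $x\mapsto x+pz$. By (2.2) and (4.3), the series $\ell$ and $\log\delta_\zeta+\frac{x}{pz}\log\kappa$ satisfy the same difference equation in $x\,\mathbb C_p[[x,z]]$. They are therefore equal. This proves (2). ∎

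Define the multiplication operator
$$G(q)=\big((1-q)^\mu\,\Xi_p\,(1-q)^{-\mu}\big)\cdot\exp\sum_i\ell(x_i,q).$$
Both $G$ and $G^{-1}$ have entries in $\mathcal A$. By Lemma 4.1,
$$G(1)=\Gamma_p(X),\qquad (1-q)^{-\mu}\,G\,(1-q)^\mu=\Xi_p\Delta_\zeta\,\kappa^{c_1(X)/(pz)}\quad\text{at }\zeta.\tag{4.4}$$

## 5. Proof of Theorem A

Put $\lambda=p/[p^2]_q$. Then $\lambda(1)=1/p$, and $v_b(\lambda)=-b$ by (4.1) and (4.2). Define
$$F(q,Q)=\widetilde T(q,Q)^{-1}\;G(q)\;\lambda^{\mu}\,\widetilde T\big(q^{p^2},-u\lambda\,Q^p\big)\,\lambda^{-\mu}.\tag{5.1}$$

**Step 1: the value at $q=1$.** By Proposition 3.1 and (4.4), $F$ is regular at $1$, and
$$F(1,Q)=S(Q)^{-1}\,\Gamma_p(X)\,p^{-\mu}\,S\big(-p^{-1}Q^p\big)\,p^\mu.$$
Since $-\pi^p/p=\pi$, we obtain
$$\Phi(t)=F(1,\pi t)\,p^{-\mu}.\tag{5.2}$$

**Step 2: the coefficients of $F^{\pm1}$ have entries in $\mathcal A$.** Each entry is an element of $\mathcal A$ divided by a product of cyclotomic polynomials. So it remains to prove regularity at a primitive $p$-th root of unity $\zeta$.

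Put $\hat Q^\beta=(1-q)^{|\beta|}Q^\beta$. We have the identities
$$\lambda\,(1-q^{p^2})=p\,(1-q),\qquad -u\lambda\,(1-q^{p^2})=\kappa\,(1-q)^p .$$
Together with (4.4), they give
$$(1-q)^{-\mu}F\,(1-q)^{\mu}=T(q,\hat Q)^{-1}\,\Xi_p\Delta_\zeta\,\kappa^{c_1(X)/(pz)}\,p^\mu\,T(q^{p^2},\kappa\hat Q^p)\,p^{-\mu}.$$
Put $w=p^2z$, so that $q^{p^2}=e^{-w}$. Since $p^{-\mu}c_1(X)p^{\mu}=c_1(X)/p$, the right side equals
$$\Big[T(q,\hat Q)^{-1}\,\Xi_p\Delta_\zeta\,T^{(p)}(q,\hat Q)\Big]\cdot p^\mu\Big[T(e^{-w},\hat Q^p)^{-1}\kappa^{c_1(X)/w}\,T(e^{-w},\kappa\hat Q^p)\Big]p^{-\mu}.$$
The first bracket is regular by Theorem 2.1(2). The second is regular by Lemma 2.2, because $\kappa(\zeta)=1$. So $F$ is regular at $\zeta$. Its constant term $G$ is invertible over $\mathcal A$, so the claim holds for $F^{-1}$ as well.

**Step 3: the estimate on the boundary.** By (4.1) and (4.2):

- $v_b(\varphi_p(q))=b$, and $v_b(\varphi_{p^k}(q))=1$ for $k\ge2$.
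- $v_b(\varphi_{p^k}(q^{p^2}))=1$ for $k\ge1$.
- If $m\ge2$ is not a power of $p$, then $\varphi_m(q)$ and $\varphi_m(q^{p^2})$ have valuation $0$, since $p\nmid\varphi_m(1)$.

Put $\alpha=\frac bp+\frac1{p(p-1)}$. By Corollary 3.2, a coefficient of $\widetilde T(q,Q)^{\pm1}$ of degree $d$ has valuation at least
$$-v(N_0)-v_b(\Pi_d(q))\ \ge\ -\alpha d-O(\log(d+2)).$$

A nonzero coefficient of $\widetilde T(q^{p^2},-u\lambda Q^p)^{\pm1}$ has degree $d=pd'$ for some $d'$. Its valuation is at least
$$-v(N_0)-bd'-v_b\big(\Pi_{d'}(q^{p^2})\big)\ \ge\ -bd'-\frac{d'}{p-1}-O(\log(d+2))=-\alpha d-O(\log(d+2)).$$

The other factors in (5.1) do not depend on $Q$. Hence, with $d=|\beta|$,
$$v_b\big((F^{\pm1})_\beta\big)\ge-\alpha d-O(\log(d+2)).$$

**Step 4: conclusion.** By Step 2 and the maximum principle, the same bound holds at $q=1$. By (5.2),
$$v\big((\Phi^{\pm1})_\beta\big)\ge\Big(\frac1{p-1}-\alpha\Big)d-O(\log(d+2))=\frac{1-b}{p}\,d-O(\log(d+2)).$$
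Taking $b$ close to $1/p$ proves the estimate in Theorem A.

**Sharpness.** Let $X$ be the blow-up of $\mathbb P^2$ at a point, with exceptional curve $E$. By homogeneity, only classes with $|\beta|=1$ contribute to the trace of $c_1(X)*_Q$. The only such class is $E$. It contributes the operator $D\mapsto(D\cdot E)E$ on $H^2$, which has trace $-1$.

By (1.2), the one-variable series $\det\Phi$ is therefore a nonzero constant times $\exp(\pi(t-t^p))$. This has radius of convergence exactly $p^{(p-1)/p^2}$ [Ro, Ch. VII]. ∎

## 6. Integrality of minors, and proof of Theorem C

The bound in Corollary 3.2 has an excess of $n$ in each pole order. For certain minors this excess disappears.

Choose a $\mathbb Z$-basis $E_1=1,E_2,\dots,E_N$ of $\Lambda$ adapted to the filtration by the sublattices $\Lambda\cap H^{\ge2k}$. Thus
$$E_i=e_i+(\text{higher degree}),\qquad e_i\in H^{2k_i},\qquad 0=k_1<k_2\le\dots\le k_N,$$
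and $(e_i)$ is a homogeneous basis of $H$. Basis vectors of equal degree may be ordered in any way. For a set of indices $J$, put $k_J=\sum_{j\in J}k_j$.

**Proposition 6.1.** *Write $S(Q)$ in the basis $(e_i)$. For any $r$, every $r\times r$ minor formed from the first $r$ rows has the form $\sum_\beta a_\beta Q^\beta/|\beta|!$ with $a_\beta\in\mathbb Z$.*

*Proof.* Let $I=\{1,\dots,r\}$. Let $M_J(q,Q)$ be the minor of $T$, in the basis $(E_i)$, with rows $I$ and columns $J$. By (K), its Taylor coefficients at $q=0$ are integers.

After conjugation by $(1-q)^\mu$, the change of basis $e_i\mapsto E_i$ tends to the identity as $q\to1$. So by Proposition 3.1,
$$(1-q)^{|\beta|+k_I-k_J}\,M_{J,\beta}(q)\tag{6.1}$$
is regular at $1$. Its value there is the $Q^\beta$-coefficient of the corresponding minor of $S$. Since $k_J\ge k_I$, the pole of $M_{J,\beta}$ at $1$ has order at most $|\beta|$.

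At a primitive $m$-th root of unity $\zeta\ne1$, we have
$$T=(\Xi_m\Delta_\zeta\,m^\mu)\cdot T(q^{m^2},Q^m)\cdot(m^{-\mu}R_\zeta).$$
The first factor is regular and lower triangular. The Cauchy–Binet formula therefore gives
$$M_J(q,Q)=\sum_{J'}M_{J'}(q^{m^2},Q^m)\,R_{J'J}(q,Q),\tag{6.2}$$
with each $R_{J'J}$ regular at $\zeta$. Hence the pole of $M_{J,\beta}$ at $\zeta$ has order at most $\lfloor|\beta|/m\rfloor$.

It follows that the product of (6.1) with $[\,|\beta|\,]_q!$ is a polynomial. It also lies in $\mathbb Z[[q]]$, so it lies in $\mathbb Z[q]$. Now set $q=1$. ∎

*Proof of Theorem C.* Take minors of size one and specialize $Q^\beta=s^{|\beta|}$. Write $M_{\{1\}}=\sum j_d(q)s^d$, and put $(q;q)_d=\prod_{i=1}^d(1-q^i)$. The preceding proof and the string equation show that
$$C_d(q):=(q;q)_d\,j_d(q)\in\mathbb Z[q],\qquad C_d(1)=c_d .$$
In particular $c_d\in\mathbb Z$.

Let $\zeta$ be a primitive $m$-th root of unity with $m\ge2$. Write $d=am+r$ with $0\le r<m$. We claim that
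$$C_{am+r}(\zeta)=c_a\,C_r(\zeta).\tag{6.3}$$

Consider the coefficient of $s^d$ in (6.2). By (6.1), a pole of order $a$ can arise only from $J'=\{1\}$ and the term $j_a(q^{m^2})s^{am}$. Also by (6.2), $R_{\{1\}\{1\}}$ agrees with $M_{\{1\}}$ modulo $s^m$. Hence
$$j_d(q)=j_a(q^{m^2})\,j_r(q)+O(z^{1-a}).$$
Since $\prod_{i=1}^{m-1}(1-\zeta^i)=m$, the polynomials $(q;q)_d$ and $(q^{m^2};q^{m^2})_a\,(q;q)_r$ have the same leading term at $\zeta$, namely $a!\,(m^2z)^a(\zeta;\zeta)_r$. This proves (6.3).

Taking $m=p$ and reducing modulo $1-\zeta$ gives $c_{ap+r}\equiv c_ac_r\pmod p$.

Finally, (6.3) gives $C_d(\zeta)=c_{d/m}$ whenever $\zeta$ has order $m\mid d$. Therefore
$$\frac1d\sum_{m\mid d}\operatorname{M\ddot ob}(m)\,c_{d/m}=\frac1d\sum_{\zeta^d=1}\zeta^{-1}C_d(\zeta).$$
The right side is the sum of the coefficients of $C_d$ in degrees congruent to $1$ modulo $d$. It is therefore an integer. ∎

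## 7. Proof of Theorem B

Put $P=p^f$. Let $K$ be the extension of $\mathbb Q_p$ generated by $\pi$ and the $(P-1)$-st roots of unity. Its ring of integers $O$ has uniformizer $\pi$.

Give $O[[s]][1/p]$ the Gauss norm $\|\cdot\|$. Let $K\langle s\rangle$ be the subring of series whose coefficients tend to zero. Consider the ring
$$\mathcal H=\Big\{\sum_{d\ge0}a_d\frac{(\pi s)^d}{d!}:\ a_d\in O\Big\}.$$
An element of $\mathcal H$ with $a_0=1$ is invertible in $\mathcal H$.

By Legendre's formula, $\pi^d/d!$ is a unit times $\pi^{{\rm dig}(d)}$, where ${\rm dig}(d)$ is the sum of the base-$p$ digits of $d$. In particular, $\mathcal H\subset O+\pi s\,O[[s]]$.

**Lemma 7.1.** *Let $h\in\mathcal H$. Suppose there are $g_\nu,g'_\nu\in K\langle s\rangle$ with $\|g_\nu\|\ge1$ and $\|g_\nu h-g'_\nu\|\to0$. Then $h\in K\langle s\rangle$.*

*Proof.* After rescaling, we may assume $\|g_\nu\|=1$. Suppose $h\notin K\langle s\rangle$. Let $j\ge0$ be the largest integer such that $\pi^j$ divides all but finitely many coefficients of $h$.

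Write $h=h_0+\pi^jh_1$, where $h_0$ is a polynomial truncation of $h$ and $h_1\in O[[s]]$. The reduction $\bar h_1$ modulo $\pi$ is not a polynomial. It is supported on the set $\{d:{\rm dig}(d)\le j\}$. This set has density zero, so it has arbitrarily long gaps.

Choose $\nu$ with $\|g_\nu h-g'_\nu\|<|\pi|^j$. Then $\bar g_\nu\bar h_1$ is a polynomial, and $\bar g_\nu$ is a nonzero polynomial. So the coefficients of $\bar h_1$ eventually satisfy a linear recurrence. A long enough gap then forces all later coefficients to vanish. This is a contradiction. ∎

Substitute $t^\beta=\chi(\beta)s^{|\beta|}$. Let $\Sigma(s)$ be the resulting specialization of $S(\pi t)$, and let $\Theta(s)$ be that of $\Phi(t)\Phi(t^p)\cdots\Phi(t^{p^{f-1}})$. Since $\chi^P=\chi$, we have
$$\Theta(s)=\Sigma(s)^{-1}\,\Phi_0^f\,\Sigma(s^P),\qquad\Phi_0=\Gamma_p(X)p^{-\mu}.$$
By Theorem A, $\Theta^{\pm1}$ have entries in $K\langle s\rangle$. We must find the eigenvalues of $\Theta(1)$. We write all matrices in the basis $(e_i)$, in blocks according to degree.

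**Step 1: triangularization on the open disc.** Since $\Sigma(0)=1$, there is a unique factorization
$$\Sigma=LDV$$
over $K[[s]]$, with $L$ block lower unitriangular, $D={\rm diag}(D_0,\dots,D_n)$, and $V$ block upper unitriangular.

Let $I_k=\{i:k_i<k\}$. For $k_i=k\le k_l$, the Schur complement formula gives
$$(DV)_{il}=\frac{\det\Sigma_{I_k\cup\{i\},\,I_k\cup\{l\}}}{\det\Sigma_{I_k,I_k}}.$$
We may reorder the basis so that $e_i$ comes first in its degree. So Proposition 6.1 applies to both the numerator and the denominator. Hence $DV$ has entries in $\mathcal H$. Since $D(0)=V(0)=1$, the matrices $D^{\pm1}$ and $V^{\pm1}$ also have entries in $\mathcal H$, and they are congruent to $1$ modulo $\pi$.

Put
$$B(s)=V(s)\,\Theta(s)\,V(s^P)^{-1}=(LD)(s)^{-1}\,\Phi_0^f\,(LD)(s^P).$$
The first expression shows that $B^{\pm1}$ have bounded coefficients. The second shows that $B$ is block lower triangular, with diagonal blocks
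$$P^{-k}D_k(s)^{-1}D_k(s^P)\ \in\ P^{-k}\big(1+\pi\,{\rm Mat}(O[[s]])\big).\tag{7.1}$$

**Step 2: $V$ has entries in $K\langle s\rangle$.** Fix $k<n$. Put $I=\{i:k_i\le k\}$ and $r=|I|$. Let $\omega=(\omega_J)$ be the row of $\wedge^rV$ indexed by $I$. Then $\omega_I=1$, and every $\omega_J$ lies in $\mathcal H$.

For $k_i=k<k_l$ we have $V_{il}=\pm\,\omega_{(I\setminus\{i\})\cup\{l\}}$. So it suffices to prove that every $\omega_J$ lies in $K\langle s\rangle$.

Put $A=P^{-k_I}\wedge^rB^{-1}$. This matrix has bounded coefficients and is block lower triangular for the grading by $k_J$. The set $I$ is the only $r$-element set with minimal $k_J$. By (7.1), the first diagonal block of $A$ is a unit of $O[[s]]$. The other diagonal blocks have entries in $p\,O[[s]]$.

Consider the product
$$A_\nu=A(s^{P^{\nu-1}})\cdots A(s^P)\,A(s).$$
Its $(I,I)$ entry is a unit. All its columns other than column $I$ tend to zero in the Gauss norm. To see this, expand each factor into its block diagonal and strictly lower parts. A nonzero term contains a bounded number of strictly lower factors. In these columns, each remaining factor contributes a multiple of $p$.

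Now define
$$Y_\nu=P^{-\nu k_I}\wedge^r\big(\Theta(s)\Theta(s^P)\cdots\Theta(s^{P^{\nu-1}})\big)^{-1}=\wedge^rV(s^{P^\nu})^{-1}\cdot A_\nu\cdot\wedge^rV(s).$$
The first expression shows that $Y_\nu$ has entries in $K\langle s\rangle$. Since $\wedge^rV$ is invertible over $O[[s]]$, the second shows that
$$\|Y_\nu-y_\nu\,\omega\|\to0$$
for some column vectors $y_\nu$ with $\|y_\nu\|\ge1$.

For each $\nu$, choose a row in which $y_\nu$ has norm at least $1$. Let $g_\nu$ and $g'_\nu$ be the entries of $Y_\nu$ in that row and in columns $I$ and $J$. Since $\omega_I=1$, we have $\|g_\nu\|\ge1$ for large $\nu$, and $\|g_\nu\omega_J-g'_\nu\|\to0$. Lemma 7.1 gives $\omega_J\in K\langle s\rangle$.

**Step 3: evaluation.** By Step 2, the matrices $V^{\pm1}$ and $B$ have entries in $K\langle s\rangle$. We may therefore set $s=1$, which gives
$$B(1)=V(1)\,\Theta(1)\,V(1)^{-1}.$$
By (7.1), $B(1)$ is block triangular. Its $k$-th diagonal block has size $b_{2k}(X)$ and lies in $P^{-k}(1+\pi\,{\rm Mat}(O))$. This proves Theorem B. ∎

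## References

[BLP] S. Bai, J. H. Lee, D. Pomerleano, *Arithmetic geometry of quantum connections on Calabi–Yau 3-folds*, arXiv:2601.01654.

[BPS] S. Bai, D. Pomerleano, P. Seidel, *P-adic Gamma classes and overconvergent Frobenius structures for quantum connections*, arXiv:2509.26295.

[CCGGK] T. Coates, A. Corti, S. Galkin, V. Golyshev, A. Kasprzyk, *Mirror symmetry and Fano manifolds*, arXiv:1212.1722.

[Dw] B. Dwork, *Bessel functions as p-adic functions of the argument*, Duke Math. J. 41 (1974).

[Gi] A. Givental, *Permutation-equivariant quantum K-theory X. Quantum Hirzebruch–Riemann–Roch in genus 0*, SIGMA 16 (2020), 031.

[GT] A. Givental, V. Tonita, *The Hirzebruch–Riemann–Roch theorem in true genus-0 quantum K-theory*, MSRI Publ. 62 (2014), 43–91; arXiv:1106.3136.

[IMT] H. Iritani, T. Milanov, V. Tonita, *Reconstruction and convergence in quantum K-theory via difference equations*, IMRN (2015); arXiv:1309.3750.

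[Ka] N. Katz, *Slope filtration of F-crystals*, Astérisque 63 (1979).

[Ko] N. Koblitz, *q-extension of the p-adic gamma function*, Trans. Amer. Math. Soc. 260 (1980).

[KS] P. Koroteev, A. Smirnov, *On the quantum K-theory of quiver varieties at roots of unity*, preprint (2024).

[Lee] Y.-P. Lee, *Quantum K-theory I: Foundations*, Duke Math. J. 121 (2004).

[LT] T. Lam, N. Templier, *The mirror conjecture for minuscule flag varieties*, Duke Math. J. 173 (2024).

[Ma] T. Mandel, *Fano mirror periods from the Frobenius structure conjecture*, arXiv:1903.12014.

[MR] T. Milanov, A. Roquefeuil, *Confluence in quantum K-theory of weak Fano manifolds and q-oscillatory integrals for toric manifolds*, arXiv:2108.08620.

[PS] D. Pomerleano, P. Seidel, *The quantum connection and its mod p reduction*, arXiv:2606.28256.

[PY] M. Porta, T. Y. Yu, *Non-archimedean quantum K-invariants*, arXiv:2001.05515.

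[Ro] A. Robert, *A Course in p-adic Analysis*, Graduate Texts in Mathematics 198, Springer, 2000.

[Sm] A. Smirnov, *Frobenius intertwiners for q-difference equations*, arXiv:2406.00206.

[Sp1] S. Sperber, *p-adic hypergeometric functions and their cohomology*, Duke Math. J. 44 (1977).

[Sp2] S. Sperber, *Congruence properties of the hyperkloosterman sum*, Compositio Math. 40 (1980).

[To] V. Tonita, *Twisted K-theoretic Gromov–Witten invariants*, Math. Ann. 372 (2018); arXiv:1508.05976.

[XZ] D. Xu, X. Zhu, *Bessel F-isocrystals for reductive groups*, Invent. Math. 227 (2022).
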